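\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\DeclareMathOperator{\iindex}{index}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}^2}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calI}{\mathcal I}
\newcommand{\calT}{\mathcal T}
\newcommand{\HS}{{\rm HS}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
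\theoremstyle{remark}
\newtheorem*{remarks*}{\bf Remarks}

\begin{document}

\title[Screening in a Fermi sea]{Complete screening, Friedel oscillations and the Friedel sum rule in Hartree theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional electron gas at zero temperature in the Hartree approximation, perturbed by a compactly supported charge of arbitrary sign and size. We prove that the gas screens the charge completely, and we find the leading oscillating term of the displaced density at infinity. We prove Friedel's sum rule, which expresses the charge through the eigenvalues of the scattering matrix and the index of the pair of Fermi projections. We also compute the leading term of the interaction energy of two distant charges.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.z}

Let $H_0=-\Delta$ and $H=H_0+V$ be Schr\"odinger operators in $L^2(\R^3)$, and let $E(\,\cdot\,;H)$ stand for the spectral measure of $H$. Consider the operator
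$$
Q_V=E((-\infty,1);H)-E((-\infty,1);H_0).
$$
The level $1$ lies in the continuous spectrum. As a rule $Q_V$ is not even compact, and its trace needs an interpretation. There are two substitutes for $-\Tr Q_V$. One is Krein's spectral shift function $\xi$. The other is the index $\Xi$ of the pair of projections. In \cite{P11}, Pushnitski extended the Birman-Schwinger principle to this index and related it to the scattering matrix $S$.

The trace of $Q_V$ has a direct physical meaning. The diagonal $\rho[V](x)=Q_V(x,x)$ is the change of density that $V$ produces in a Fermi gas, so the trace is the displaced charge. In a metal, however, $V$ is not given in advance. It is generated by an impurity with charge distribution $\nu$ together with the displaced electrons. For a homogeneous background this leads to the Hartree (or reduced Hartree-Fock) equation
\begin{equation}
-\Delta V=4\pi\alpha\,(\rho[V]-\nu),
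\label{z1}
\end{equation}
where $\alpha>0$ is the strength of the Coulomb interaction. The theory of impurities in metals, which goes back to Friedel \cite{F1,F2}, rests on four assertions.
\begin{enumerate}[\rm (a)]
\item The displaced charge is equal to the charge $Z$ of the impurity.
\item The displaced density oscillates at infinity like $\abs{x}^{-3}\cos(2\abs{x}+\mathrm{const})$.
\item The scattering phases at the Fermi level, suitably normalised, add up to $Z$.
\item Two impurities at a distance $\ell$ interact through a potential of the form $\ell^{-3}\cos(2\ell+\mathrm{const})$ instead of the Coulomb potential.
\end{enumerate}
These assertions are usually derived either to first order in $\nu$ \cite{LV,GV}, or by treating $V$ as a given rapidly decaying function. The first method does not cover real nuclei. The second one assumes the screening, and moreover, by (b), the true potential is not even integrable.

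The rigorous results known to us are as follows. Complete screening holds in the Thomas-Fermi model \cite{LS} and in the Thomas-Fermi-von Weizs\"acker model \cite{CE}; these models have no Fermi surface. In the reduced Hartree-Fock model of an insulator the screening is only partial \cite{CL}. Levitt \cite{Lev} proved complete screening in the reduced Hartree-Fock model of a crystal for small defects at positive temperature. At zero temperature, Frank, Lewin, Lieb and Seiringer \cite{FLLS} provided the variational framework for local perturbations of the Fermi sea, which we use below; see also \cite{CCS} for slab-like defects. For a given potential, the equality between the displaced charge and $-\xi$ was proved in \cite{KKN}. As far as we know, (a)--(d) have not been proved for the nonlinear problem \eqref{z1}, even for small $\nu$.

We prove all four assertions for every $\alpha>0$ and every compactly supported finite signed measure $\nu$. In particular, point nuclei of any charge are allowed. Equation \eqref{z1} has exactly one square integrable solution, and it describes the ground state. For this solution,
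$$
\int_{\abs{x}<L}\rho[V]\,dx=Z+O(L^{-1}),
\qquad
\rho[V](x)\approx-\frac{\Re\bigl(e^{2i\abs{x}}f(x/\abs{x})\bigr)}{4\pi^2\varepsilon\abs{x}^3},
$$
where $f$ is the backscattering amplitude of $V$ and $\varepsilon=1+\alpha/8\pi$. If $e^{i\theta_n}$, $\abs{\theta_n}<\pi$, are the eigenvalues of $S$, then
\begin{equation}
Z=\frac1{2\pi}\sum_n\theta_n-\Xi .
\label{z2}
\end{equation}
Thus the index of \cite{P11} is the part of the impurity charge which the scattering matrix does not see.

The proof is based on a coincidence of exponents. The variational principle gives $V\in L^2(\R^3)$. In dimension three, $L^2$ is precisely the endpoint class for the limiting absorption principle \cite{IS,KT}. This yields a pointwise bound on the nonlinear part of $\rho[V]$ which is quadratic in $V$ and critical in $L^2$ (Lemma~\ref{lma.b2}). The tail of $V$ is small in the critical norm, and so an argument in the spirit of Brezis and Kato \cite{BrK} improves the decay without any smallness of $\nu$.

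The paper is organised as follows. The results are stated in Section~\ref{sec.a}. In Section~\ref{sec.b} we estimate the density, and in Section~\ref{sec.c} we solve \eqref{z1}. Section~\ref{sec.d} develops a calculus of functions with oscillating tails. Assertions (a) and (b) are proved in Section~\ref{sec.e}, (c) in Section~\ref{sec.f}, and (d) in Section~\ref{sec.g}.

\section{Main results}\label{sec.a}

\subsection{The model}
Throughout the paper, $\alpha>0$, $\nu$ is a finite signed measure on $\R^3$ with compact support, and $Z=\nu(\R^3)$. All potentials are real. We write $r=\abs{x}$, $\omega=x/r$ and $\wh u(p)=\int e^{-ip\cdot x}u(x)dx$. The resolvents of $H_0$ and $H$ are $R_0(z)$ and $R(z)$. Scaling reduces any Fermi momentum to $1$. To include $q$ spin states, replace $\alpha$ by $q\alpha$ and $\nu$ by $\nu/q$.

The density $\rho_Q$ of a locally trace class operator $Q$ is defined by $\Tr(\phi Q\phi)=\int\phi^2\rho_Q\,dx$ for real $\phi\in C_0^\infty$. We shall see that $\rho[V]=\rho_{Q_V}$ is defined and belongs to $L^2$ for every $V\in L^2$. Equation \eqref{z1} is understood in the sense of distributions.

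Let $P=E((-\infty,1);H_0)$. A self-adjoint operator $Q$ is called admissible if $0\leq P+Q\leq I$ and
$$
\calT(Q)=\Tr\abs{H_0-I}^{1/2}(P^\perp QP^\perp-PQP)\abs{H_0-I}^{1/2}<\infty .
$$
The operator under the trace sign is non-negative.

\begin{proposition}\cite[Theorems~2.1 and 2.2]{FLLS}\label{prp.a1}
An admissible $Q$ is locally trace class, and $\rho_Q\in L^2+L^{5/3}$. If $V\in L^2\cap L^{5/2}$, then $Q_V$ is admissible, and the minimum
$$
\calE(V)=\min_{Q\text{ admissible}}\Bigl(\calT(Q)+\int V\rho_Q\,dx\Bigr)
$$
is attained at $Q=Q_V$.
\end{proposition}

The Coulomb energy is $D(u)=(2\pi^2)^{-1}\int\abs{\wh u(p)}^2\abs{p}^{-2}dp\in[0,\infty]$. Since $D(\nu)$ may be infinite, we fix a real radial $\varphi\in C_0^\infty$ with $\int\varphi=1$ and set
$$
\wt\nu=\nu*\varphi,\qquad U=\alpha(\wt\nu-\nu)*\abs{x}^{-1}.
$$
The function $U$ has compact support and lies in $L^p$ for $p<3$. The Hartree energy and the ground state energy are
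$$
\calF(Q)=\calT(Q)+\int U\rho_Q\,dx+\frac\alpha2D(\rho_Q-\wt\nu),
\qquad
e(\nu)=\inf_{Q\text{ admissible}}\calF(Q).
$$
For smooth $\nu$, the functional $\calF$ differs from $\calT(Q)+\frac\alpha2D(\rho_Q-\nu)$ by a constant, and this constant is additive for well separated impurities.

\begin{theorem}\label{thm.a1}
Equation \eqref{z1} has exactly one solution $V\in L^2(\R^3)$. The operator $Q_V$ minimises $\calF$, and every minimiser of $\calF$ has the density $\rho[V]$.
\end{theorem}

\subsection{Screening and oscillations}
Let $V$ be this solution. Denote $[u,v]=\int uv\,dx$ (without complex conjugation) and $e_\omega(y)=e^{-i\omega\cdot y}$. The backscattering amplitude at the Fermi level is
\begin{equation}
f(\omega)=-\frac{\wh V(2\omega)-b(\omega)}{4\pi},
\qquad
b(\omega)=[Ve_\omega,R(1+i0)Ve_\omega].
\label{a1}
\end{equation}
Here $\wh V(p)$ is understood as the limit of the integrals over large balls centred at the origin. Recall that $\varepsilon=1+\alpha/8\pi$.

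\begin{theorem}\label{thm.a2}
Let $V$ be the solution of \eqref{z1} and $\rho=\rho[V]$. Then:
\begin{enumerate}[\rm (i)]
\item the limits in \eqref{a1} exist, $f$ is H\"older continuous, and for some $\delta>0$, as $r\to\infty$,
\begin{equation}
\rho(x)=-\frac{\Re(e^{2ir}f(\omega))}{4\pi^2\varepsilon\, r^3}+O(r^{-3-\delta}),
\qquad
V(x)=\pi\alpha\rho(x)+O(r^{-3-\delta});
\label{a2}
\end{equation}
\item $\int_{\abs{x}<L}\rho\,dx=Z+O(L^{-1})$ as $L\to\infty$;
\item if $f_s$ is the amplitude corresponding to the impurity $s\nu$, then $s\mapsto f_s\in L^2(\Sph)$ is real analytic on $\R$, and
$f_s(\omega)=\frac{\alpha s}{4\varepsilon}\wh\nu(2\omega)+O(s^2)$ in $L^2(\Sph)$ as $s\to0$.
\end{enumerate}
\end{theorem}

\begin{remarks*}
\begin{enumerate}[1.]
\item For a fixed rapidly decaying potential, the first formula in \eqref{a2} without the factor $\varepsilon$ is Friedel's formula \cite{F2}. The number $\varepsilon$ is the value of Lindhard's dielectric function at twice the Fermi momentum. To first order in $\nu$ we recover the formula of linear response theory \cite{LV}.
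\item Suppose that $\wh\nu$ does not vanish identically on the sphere $\abs{p}=2$; this is so for a point nucleus. By (iii), $f_s\neq0$ for all $s$ outside a discrete set. For such $s$ the rate $r^{-3}$ is exact, and neither $\rho$ nor $V$ is integrable.
\end{enumerate}
\end{remarks*}

\subsection{The sum rule}
Let $(\gamma u)(\omega)=2^{-1/2}(2\pi)^{-3/2}\wh u(\omega)$, $\omega\in\Sph$. The scattering matrix at the Fermi level is the unitary operator in $L^2(\Sph)$ given by (see \cite{Y,FS})
\begin{equation}
S=I-2\pi i\,\gamma\bigl(V-VR(1+i0)V\bigr)\gamma^*.
\label{a3}
\end{equation}
We set
\begin{equation}
\xi=\frac{\wh V(0)}{4\pi^2}+\frac1\pi\arg{\det}_2\bigl(I+VR_0(1+i0)\bigr),
\label{a4}
\end{equation}
where the argument is continued from $z=-\infty$ through the upper half-plane. For potentials of class $C_0^\infty$, this is the value of Krein's spectral shift function at the point $1$, see \cite[Chapter~9]{Y}. Following \cite{P11}, we say that the index exists if $\pm1\notin\sigma_{\rm ess}(Q_V)$, and then
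$$
\Xi=\iindex\bigl(P,E((-\infty,1);H)\bigr)=\dim\Ker(Q_V+I)-\dim\Ker(Q_V-I).
$$

\begin{theorem}\label{thm.a3}
Let $V$ be the solution of \eqref{z1}. Then:
\begin{enumerate}[\rm (i)]
\item $\xi=-Z$;
\item $S-I$ is trace class and $\det S=e^{2\pi iZ}$;
\item if $-1\notin\sigma(S)$, then the index $\Xi$ exists and \eqref{z2} holds true.
\end{enumerate}
\end{theorem}

If $\nu$ is radial, then so is $V$, by uniqueness. In this case \eqref{z2} takes Friedel's form $Z=\frac1\pi\sum_l(2l+1)\delta_l-\Xi$, with the phase shifts $\delta_l$ taken in $(-\pi/2,\pi/2)$.

\subsection{Two impurities}
\begin{theorem}\label{thm.a4}
Let $\nu_1$, $\nu_2$ be two impurities, and let $f_1$, $f_2$ be their amplitudes \eqref{a1}. Then for some $\delta>0$, as $\ell\to\infty$,
\begin{multline*}
e\bigl(\nu_1+\nu_2(\cdot-\ell\omega)\bigr)-e(\nu_1)-e(\nu_2)
\\
=\frac{\Re\bigl(e^{2i\ell}f_1(\omega)f_2(-\omega)\bigr)}{\pi\ell^3}+O(\ell^{-3-\delta}),
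\end{multline*}
uniformly in $\omega\in\Sph$.
\end{theorem}

The left hand side includes the direct Coulomb energy $\alpha Z_1Z_2/\ell+\cdots$ of the two impurities, which is therefore cancelled exactly. For fixed scatterers in an ideal gas, formulas of this type are known in physics, see e.g.\ \cite{BW}. We do not treat periodic backgrounds or exchange terms, and we make no attempt to optimise $\delta$.

\section{The density as a function of the potential}\label{sec.b}

\subsection{Resolvent bounds}
We denote $\jap{x}=(1+\abs{x}^2)^{1/2}$ and $\norm{u}_{p,s}=\norm{\jap{x}^su}_p$; the corresponding space is $L^p_s$. The norm of an operator from $L^p$ to $L^q$ is $\norm{\cdot}_{p\to q}$. The resolvent $R_0(z)$ is the convolution with
$$
g_z(x)=\frac{e^{ik\abs{x}}}{4\pi\abs{x}},\qquad k^2=z,\quad \Im k>0,
$$
and we write $g_z^x=g_z(x-\cdot)$.

\begin{proposition}\label{prp.b1}
{\rm (i) \cite{KRS}} One has $\norm{R_0(z)}_{4/3\to4}\leq C\abs{z}^{-1/4}$ for $z\notin[0,\infty)$.

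{\rm (ii) \cite{IS,KT}} If $V\in L^2(\R^3)$, then $H$ has no positive eigenvalues, and $\norm{R(1+it)}_{4/3\to4}$ is bounded for $0<\abs{t}\leq1$.
\end{proposition}

In (ii), the bound away from the eigenvalues is due to Ionescu and Schlag, and the absence of eigenvalues to Koch and Tataru.

Let $V\in L^2$. Choose $M\geq1$ with $\inf\sigma(H)>-M$. One value of $M$ serves for all $V$ in a bounded subset of $L^2$, and our constants may depend on $M$. Let $\Gamma$ be the boundary of the rectangle $[-M,1]\times[-1,1]$, run anti-clockwise from $1+i0$ to $1-i0$. Off the spectrum, $R(z)$ maps $H^{-1}\supset L^{4/3}$ into $H^1\subset L^4$. Hence
$$
\beta=\beta(V)=\sup_{z\in\Gamma\setminus\{1\}}\norm{R(z)}_{4/3\to4}<\infty .
$$
Multiplication by $h\in L^2$ maps $L^4$ into $L^{4/3}$ with norm $\norm{h}_2$. So if $\beta\norm{h}_2\leq1/2$, then the resolvent of $H+h$ is given on $\Gamma$ by the series
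\begin{equation}
\sum_{n\geq0}R(z)(-hR(z))^n,
\label{b1}
\end{equation}
and it differs from $R(z)$ by at most $2\beta^2\norm{h}_2$ in the norm $\norm{\cdot}_{4/3\to4}$.

We factorise $V=G^*JG$, where $Gu=(V_+^{1/2}u,V_-^{1/2}u)$, $V_\pm=\max(\pm V,0)$, and $J=\diag(I,-I)$. The operator $G$ is bounded from $L^4$ to $L^2\oplus L^2$. With $T_0(z)=GR_0(z)G^*$, the resolvent identity gives
\begin{equation}
\begin{split}
(J+T_0)^{-1}&=J-JGRG^*J,\\
R-R_0&=-R_0G^*(J+T_0)^{-1}GR_0=-R_0(V-VRV)R_0 .
\end{split}
\label{b2}
\end{equation}
In particular, $(J+T_0(z))^{-1}$ is bounded on $\Gamma$.

\subsection{The linear and the nonlinear parts}
Introduce the function
$$
X(x)=\frac{\sin2r-2r\cos2r}{32\pi^3r^4}.
$$
Its Fourier transform is $\chi(\abs{p})$, where $\chi$ is the Lindhard function (see \cite{GV})
\begin{equation}
\chi(p)=\frac1{8\pi^2}\Bigl(1+\frac{4-p^2}{4p}\log\Bigl|\frac{2+p}{2-p}\Bigr|\Bigr).
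\label{b3}
\end{equation}
It is even, continuous and positive, and at infinity it is an analytic function of $p^{-2}$ which tends to zero. We note that $\chi(0)=1/4\pi^2$ and $\chi(2)=1/8\pi^2$.

\begin{lemma}\label{lma.b1}
For $V\in L^2$, the operator $Q_V$ is locally trace class and
\begin{equation}
\rho[V]=-X*V+N[V],\qquad N[V]=B(V,V),
\label{b4}
\end{equation}
where
$$
B(u,v)(x)=-\frac1{2\pi i}\int_\Gamma[ug_z^x,R(z)vg_z^x]\,dz .
$$
\end{lemma}
\begin{proof}
Since $1$ is not an eigenvalue, $Q_V=-\frac1{2\pi i}\int_\Gamma(R-R_0)dz$, where the integral is a strong principal value at $z=1$. For $\phi\in C_0^\infty$ we have
$$
\norm{\phi R_0(z)G^*}_\HS^2\leq C\int\abs{V(y)}\jap{y}^{-2}dy<\infty
$$
uniformly on $\Gamma$. By \eqref{b2}, $\phi(R-R_0)\phi$ is bounded on $\Gamma$ in the trace norm, and the density of $R(z)-R_0(z)$ is
$-(g_z^2*V)(x)+[Vg_z^x,R(z)Vg_z^x]$.
It remains to note that $k$ runs from $1$ to $-1$, so that
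$$
\frac1{2\pi i}\int_\Gamma g_z(x)^2dz=-\frac1{16\pi^3 ir^2}\int_{-1}^1ke^{2ikr}dk=-X(x).\qedhere
$$
\end{proof}

The next lemma is the main estimate of the paper. Set
$$
w(x)=\abs{x}^{-2}\jap{x}^{-1},\qquad \calI[u]=\bigl(\abs{u}^{4/3}*w^{2/3}\bigr)^{3/4}.
$$
For each $x$, the quantity $\calI[u](x)$ is a weighted $L^{4/3}$ norm of $u$.

\begin{lemma}\label{lma.b2}
{\rm (i)} If $\norm{A(z)}_{4/3\to4}\leq1$ on $\Gamma$, then
$$
\int_\Gamma\bigl|[ug_z^x,A(z)vg_z^x]\bigr|\,\abs{dz}\leq C\,\calI[u](x)\,\calI[v](x).
$$
{\rm (ii)} For $0\leq s<3/4$ one has
$$
\norm{\calI[u]}_{4,s}\leq C\norm{u}_{2,s},\quad
\norm{\calI[u]}_{12/5}\leq C\norm{u}_{3/2},\quad
\norm{\calI[u]}_\infty\leq C\norm{u}_{8/3}.
$$
\end{lemma}
\begin{proof}
(i) On the right side of the rectangle $\Im k\geq c\abs{\Im z}$, and on the other sides $\Im k\geq c$. Therefore
\begin{equation}
\int_\Gamma\abs{g_z(x)}^2\abs{dz}\leq Cw(x).
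\label{b5}
\end{equation}
By Minkowski's inequality in $L^{3/2}(\Gamma)$,
$$
\Bigl(\int_\Gamma\norm{ug_z^x}_{4/3}^2\abs{dz}\Bigr)^{2/3}
\leq\int\abs{u(y)}^{4/3}\Bigl(\int_\Gamma\abs{g_z(x-y)}^2\abs{dz}\Bigr)^{2/3}dy,
$$
which is at most $C\,\calI[u](x)^{4/3}$. Now apply the Cauchy-Schwarz inequality on $\Gamma$.

(ii) We have $w^{2/3}\leq\abs{x}^{-2}$. By the Stein-Weiss inequality \cite{SW}, the convolution with $\abs{x}^{-2}$ is bounded from $L^{3/2}_\sigma$ to $L^3_\sigma$ for $0\leq\sigma<1$. Taking $\sigma=4s/3$, we get the first bound. By the Hardy-Littlewood-Sobolev inequality, the same convolution maps $L^{9/8}$ to $L^{9/5}$; this gives the second bound. The third one holds because $w^{2/3}\in L^2$.
\end{proof}

It follows that
\begin{equation}
\norm{B(u,v)}_{2,s+s'}\leq C\beta\norm{u}_{2,s}\norm{v}_{2,s'},\qquad 0\leq s,s'<3/4 .
\label{b6}
\end{equation}
Using also \eqref{b1}, for $\beta\norm{h}_2\leq1/2$ we get
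\begin{equation}
\abs{N[V+h]-N[V]}\leq C\beta\,\calI[h](\calI[V]+\calI[h])+C\beta^2\norm{h}_2\,\calI[V]^2 .
\label{b7}
\end{equation}
Thus $V\mapsto\rho[V]$ is locally Lipschitz in $L^2$, and $\norm{N[V]}_2\leq C\norm{V}_2^2$ when $\norm{V}_2$ is small.

\subsection{The determinant}\label{sec.b3}
Let $V\in L^{3/2}\cap L^2$. By the Hardy-Littlewood-Sobolev inequality, $\norm{T_0(z)}_\HS\leq C\norm{V}_{3/2}$. In the Hilbert-Schmidt norm, $T_0(z)$ is continuous in $z$ up to both sides of the cut, by dominated convergence. It is also continuous in $V\in L^{3/2}$, uniformly in $z$. So
$$
d_V(z)={\det}_2(I+VR_0(z))={\det}_2(I+JT_0(z))
$$
is jointly continuous. It does not vanish on $\Gamma$, including the points $1\pm i0$, because $(J+T_0)^{-1}$ is bounded there. Moreover $d_V(-M)>0$, as one sees by considering $sV$, $0\leq s\leq1$. We fix the branch of $\log d_V$ which is real at $-M$. The usual differentiation formula for $\det_2$ gives
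\begin{equation}
\partial_z\log d_V=-\Tr(R_0VRVR_0),
\qquad
\partial_s\log d_{sV}=\Tr V\bigl((H_0+sV-z)^{-1}-R_0\bigr).
\label{b8}
\end{equation}

\section{Proof of Theorem~\ref{thm.a1}}\label{sec.c}

1. By Proposition~\ref{prp.a1}, for $V,V'\in L^2\cap L^{5/2}$ we have $\calE(V)\leq0$ and
\begin{equation}
[V'-V,\rho[V']]\leq\calE(V')-\calE(V)\leq[V'-V,\rho[V]].
\label{c1}
\end{equation}
Since $\rho[\cdot]$ is continuous, $\calE$ is differentiable with derivative $\rho[V]$. For $W\in H^1\subset L^2\cap L^{5/2}$ set
$$
\calG(W)=\calE(U+W)-[W,\wt\nu]-\frac1{8\pi\alpha}\norm{\nabla W}_2^2 .
$$
This functional is weakly upper semicontinuous, because $\calE$ is an infimum of continuous affine functionals. The equation $\calG'(W)=0$ is exactly \eqref{z1} for $V=U+W$.

2. Let us show that $\calG$ attains its supremum. Let $W_n$ be a maximising sequence and $V_n=U+W_n$. We have $\calE\leq0$ and $\abs{[W,\wt\nu]}\leq C\norm{\nabla W}_2$. Hence $\norm{\nabla W_n}_2\leq C$ and $\calE(V_n)\geq-C$. Let $\Pi$ be the Fourier projection onto $\abs{p}\leq1$; then $\norm{(I-\Pi)V_n}_2\leq C$.

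If $\Pi V_n\neq0$, put $\phi=\tau\,\Pi V_n/\norm{\Pi V_n}_2$ with a small $\tau>0$. Then $\phi\in L^2\cap L^{5/2}$ and
$\calT(Q_\phi)\leq-[\phi,\rho[\phi]]\leq C\tau^2$.
We use $Q_\phi$ as a trial state for $\calE(V_n)$ and apply \eqref{b4}:
$$
-C\leq\calE(V_n)\leq C\tau^2-\tau\norm{\Pi V_n}_2\min_{\abs{p}\leq1}\chi+C\tau^2\norm{V_n}_2 .
$$
Fixing $\tau$ small enough, we see that $\norm{V_n}_2$ is bounded. So $W_n$ is bounded in $H^1$, and a weak limit point is a maximiser. This proves the existence of a solution.

3. Let $W\in H^1$ and $V=U+W$. Completing the square, for any admissible $Q$ we find
\begin{equation}
\calF(Q)=\calG(W)+\bigl(\calT(Q)+[V,\rho_Q]-\calE(V)\bigr)+\frac\alpha2D\Bigl(\rho_Q-\wt\nu+\frac{\Delta W}{4\pi\alpha}\Bigr).
\label{c2}
\end{equation}
The last two terms are non-negative. Now let $V\in L^2$ be any solution of \eqref{z1}. Then $W=V-U\in H^2$, and both terms vanish for $Q=Q_V$. Thus $Q_V$ is a minimiser and $e(\nu)=\calG(W)$. For any other minimiser the last term must vanish, so its density is $\rho[V]$. In particular, two solutions have the same density. Their difference is then a harmonic function in $L^2$, and so it is zero.
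\qed

\section{Functions with oscillating tails}\label{sec.d}

\subsection{A convolution algebra}
Let $\calA$ be the class of real Radon measures $u$ on $\R^3$ which, outside some ball, are given by a function with
\begin{equation}
u(x)=r^{-3}\Re\bigl(a_u(\omega)e^{2ir}\bigr)+O(r^{-3-\delta}),\qquad a_u\in C^\delta(\Sph),
\label{d1}
\end{equation}
for some $\delta\in(0,1)$. We identify locally integrable functions with measures. For example, $\nu\in\calA$ with $a_\nu=0$, and $X\in\calA$ with $a_X=-1/16\pi^3$. Every $u\in\calA$ is the sum of a finite measure and an $L^2$ function, so Fourier transforms and convolutions are well defined. From now on, $\delta$ is a positive number which may decrease from line to line.

\begin{lemma}\label{lma.d1}
Let $u,v\in\calA$. Then:
\begin{enumerate}[\rm (i)]
\item $\wh u$ is bounded and H\"older continuous, and
$\int_{\abs{y}<L}e^{-ip\cdot y}u(dy)=\wh u(p)+O(L^{-\delta})$ uniformly in $p$;
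\item $u*v\in\calA$ and $a_{u*v}(\omega)=a_u(\omega)\wh v(2\omega)+a_v(\omega)\wh u(2\omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $y=s\theta$, $\theta\in\Sph$, and integrate by parts in $s$. The leading term of \eqref{d1} contributes to the integral over $L<s<L'$, where $L'\leq2L$, at most
$$
C\sum_\pm\int_{\Sph}\min\bigl(1,L^{-1}\abs{2\pm p\cdot\theta}^{-1}\bigr)d\theta\leq CL^{-1/2}.
$$
Here we used $\min(1,t)\leq t^{1/2}$. Summation over dyadic shells gives the convergence. The integral over $\abs{y}<L$ has Lipschitz constant $O(L)$ in $p$, and the H\"older continuity follows.

(ii) Let $r$ be large. By symmetry, it suffices to show that the integral of $v(x-y)u(dy)$ over the half-space $\abs{y}<\abs{x-y}$ equals
\begin{equation}
r^{-3}\Re\bigl(a_v(\omega)\wh u(2\omega)e^{2ir}\bigr)+O(r^{-3-\delta}).
\label{d2}
\end{equation}
For $\abs{y}<r^{1/4}$ we have $v(x-y)=r^{-3}\Re(a_v(\omega)e^{2ir-2i\omega\cdot y})+O(r^{-3-\delta})$. The variation of $u$ in this ball is $O(\log r)$. By (i), the ball contributes \eqref{d2}.

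In the rest of the half-space, $\abs{x-y}\geq c(r+\abs{y})$, and the remainders in \eqref{d1} contribute $O(r^{-3-\delta})$. For the leading terms, consider a shell $L<s<2L$ with $L\geq r^{1/4}$. Fix $\theta$, and let $\vartheta$ be the angle between $\theta$ and $\omega$. We get integrals of the form $\int A(s)e^{\pm i\psi(s)}ds$ over an interval, where
$$
\psi(s)=2s\pm2\abs{x-s\theta},\qquad \abs{A(s)}\leq CL^{-1}(r+L)^{-3}.
$$
On intervals of length $L^{1/2}$, the oscillation of $A$ is at most $CL^{-1-\delta}(r+L)^{-3}$. The derivative $\psi'$ is monotone, and
$$
\abs{\psi'(s)}\geq\frac{r^2\sin^2\vartheta}{\abs{x-s\theta}^2}\geq\frac{r^2\sin^2\vartheta}{(r+2L)^2}.
$$
We freeze $A$ on each interval of length $L^{1/2}$ and use van der Corput's first derivative test. This bounds the integral over $s$ by
$$
C(r+L)^{-3}\Bigl(L^{-\delta}+\min\bigl(1,L^{-1/2}(1+L/r)^2\sin^{-2}\vartheta\bigr)\Bigr).
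$$
Integration over $\theta$, again with $\min(1,t)\leq t^{1/2}$, gives
$C(r+L)^{-3}(L^{-\delta}+L^{-1/4}(1+L/r))$. The sum over dyadic $L\geq r^{1/4}$ is $O(r^{-3-\delta})$.
\end{proof}

\subsection{The screened Coulomb kernel}
Define $K\in L^2(\R^3)$ by
$$
\wh K(p)=m(\abs{p}),\qquad m(p)=\frac{4\pi\alpha}{p^2+4\pi\alpha\chi(p)}.
$$
Note that $m(2)=\pi\alpha/\varepsilon$ and $1-\chi(2)m(2)=1/\varepsilon$. By \eqref{b4}, for $V\in L^2$ equation \eqref{z1} is equivalent to
\begin{equation}
V=K*(N[V]-\nu).
\label{d3}
\end{equation}

\begin{lemma}\label{lma.d2}
One has $K\in\calA$, $a_K=m(2)^2/16\pi^3$ and $\abs{K(x)}\leq C\abs{x}^{-1}\jap{x}^{-2}$. The convolution with $K$ is bounded from $L^2$ to $H^2$, and it is bounded in $L^2_s$ for $0\leq s<1$.
\end{lemma}
\begin{proof}
The function $m$ is even, smooth away from $\pm2$, and is a symbol of order $-2$ at infinity. By \eqref{b3}, it is uniformly H\"older continuous of every order less than one. Hence $m(\abs{p})$ is a multiplier in $H^s$ for $0\leq s<1$, and the mapping properties follow. Since $m(\abs{p})-4\pi\alpha(1+\abs{p}^2)^{-1}$ is integrable, $K-\alpha e^{-r}/r$ is bounded.

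Put $n=m+m(2)^2\chi$. The partial derivative of $m$ with respect to $\chi$ is $-m^2$, so the leading singularities at $t=p-2=0$ cancel. More precisely, $n'$ is continuous, $n''=O(\log^2\abs{t})$ and $n'''=O(\abs{t}^{-1}\abs{\log\abs{t}})$. Thus $(pn)''\in L^1(\R)$, and its modulus of continuity in $L^1$ is $O(h^{1/2})$. Integrating by parts twice, we get
$$
K(x)+m(2)^2X(x)=\frac1{4\pi^2r}\int_\R pn(p)\sin(pr)\,dp=O(r^{-7/2}).\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{thm.a2}}\label{sec.e}

In this section $V$ is the solution of \eqref{z1} and $N=N[V]$.

\subsection{Decay of the potential}
\begin{lemma}\label{lma.e1}
One has $V\in L^p$ for $1<p<3$, and $V(x)=O(r^{-3}\log r)$ as $r\to\infty$. Moreover, $\calI[V](x)\leq C\jap{x}^{-3/2}$.
\end{lemma}
\begin{proof}
1. Let $s=9/20$. Write $V=V'+V''$, where $V'$ is the restriction of $V$ to a ball $\abs{x}<L$. By \eqref{d3},
$$
V=u_0+\mathcal LV,\qquad u_0=K*(B(V,V')-\nu),\quad \mathcal Lu=K*B(u,V'').
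$$
Here $B$ is the bilinear map defined by the fixed operator $H$. By \eqref{b6} and Lemma~\ref{lma.d2}, we have $u_0\in L^2_s$. For the same reason, the norm of $\mathcal L$, both in $L^2$ and in $L^2_s$, is at most $C\beta\norm{V''}_2$. This is less than one for large $L$. Hence $V=\sum_n\mathcal L^nu_0\in L^2_s$.

2. Now \eqref{b6} gives $N\in L^2_{9/10}$, and so $V\in L^2_{9/10}\subset L^{4/3}$. Since $K\in L^2_{9/10}$, the Cauchy-Schwarz inequality gives $\abs{K*N}\leq C\jap{x}^{-9/10}$. The function $K*\nu$ is $O(r^{-3})$ at infinity and lies in $L^p$ for $1<p<3$. Thus $V\in L^{8/3}_{9/10}$. By Lemma~\ref{lma.b2}(ii), $\calI[V]$ is bounded, and for large $r$
$$
\calI[V](x)\leq Cr^{-3/2}\norm{V}_{4/3}+C\norm{V}_{L^{8/3}(\abs{y}>r/2)}\leq Cr^{-9/10}.
$$
Therefore $\abs{N}\leq C\jap{x}^{-9/5}$.

3. If $\abs{N}\leq C\jap{x}^{-a}$ with $0<a\leq3$, then \eqref{d3} gives $V=O(r^{-a}\log r)$. If $V=O(r^{-a})$, then $\calI[V]=O(r^{3/4-a})$ for $3/4<a<9/4$, and $\calI[V]=O(r^{-3/2})$ for $a>9/4$. Since $\abs{N}\leq C\calI[V]^2$, we obtain successively $V=O(r^{-a})$ with $a=1.75$, $1.95$ and $2.3$. The last value exceeds $9/4$, so $\abs{N}\leq C\jap{x}^{-3}$, and the lemma follows.
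\end{proof}

\subsection{The tail of the nonlinear part}
For $z=1+it$, $z'=1+it'$ with $t,t'\in(0,1]$, the kernel of $R_0(z)-R_0(z')$ is bounded by $C\abs{t-t'}$. Interpolation with Proposition~\ref{prp.b1}(i) gives $\norm{R_0(z)-R_0(z')}_{8/7\to8}\leq C\abs{t-t'}^{1/2}$. Next,
$$
R(z)-R(z')=(I-R(z)V)(R_0(z)-R_0(z'))(I-VR(z')),
$$
and $VR(z)$ is uniformly bounded from $L^{4/3}$ to $L^{8/7}$, because $V\in L^{8/5}$. So for $u,v$ in a bounded subset of $L^{8/7}\cap L^{4/3}$,
\begin{equation}
\abs{[u,(R(z)-R(z'))v]}\leq C\abs{t-t'}^{1/2}.
\label{e1}
\end{equation}
It follows that $R(1+i0):L^{4/3}\to L^4$ exists as a weak limit, and so $b(\omega)$ is well defined. It is H\"older continuous, since $V\in L^{4/3}_{1/2}$.

Let $F(z,x)=[Vg_z^x,R(z)Vg_z^x]$. For $z=1+it$, $0<t\leq1$, set
$$
F_0(z,x)=(4\pi r)^{-2}e^{2ir-tr}b(\omega),\qquad F_0(\overline z,x)=\overline{F_0(z,x)},
$$
and set $F_0=0$ on the other three sides of $\Gamma$.

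\begin{lemma}\label{lma.e2}
As $r\to\infty$, one has $\int_\Gamma\abs{F(z,x)-F_0(z,x)}\,\abs{dz}=O(r^{-3-\delta})$. In particular, $N\in\calA$ and $a_N=-b/16\pi^3$.
\end{lemma}
\begin{proof}
Since $F(\overline z,x)=\overline{F(z,x)}$, it suffices to consider $\Im z>0$. Let $L=r^{1/4}$, and split $V=V'+V''$ at $\abs{y}=L$. Using $V(y)=O(\abs{y}^{-5/2})$, we get
$$
\calI[V''](x)\leq Cr^{-3/2}L^{-1/4},\qquad \norm{V''}_{4/3}\leq CL^{-1/4}.
$$
By Lemmas~\ref{lma.b2}(i) and \ref{lma.e1}, we may replace the two outer factors $V$ in $F$ by $V'$. The error in $L^1(\Gamma)$ is $O(r^{-3}L^{-1/4})$.

After this replacement, the contribution of $\Gamma$ outside the segment $z=1+it$, $0<t<r^{-3/4}$, is $O(\exp(-cr^{1/4}))$, and the same is true for $F_0$. On this segment $k=1+it/2+O(t^2)$. Hence for $\abs{y}\leq2L$
\begin{equation}
g_z(x-y)=\frac{e^{ir-tr/2}}{4\pi r}\bigl(e_\omega(y)+O(r^{-1/2})\bigr).
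\label{e2}
\end{equation}
Using \eqref{e1}, we obtain
$$
[V'g_z^x,R(z)V'g_z^x]=(4\pi r)^{-2}e^{2ir-tr}\bigl(b(\omega)+O(r^{-1/2}+L^{-1/4}+t^{1/2})\bigr).
$$
Integration over $t$ proves the estimate. Finally,
$$
-\frac1{2\pi i}\int_\Gamma F_0\,dz=-\frac1\pi\Re\int_0^1F_0(1+it,x)\,dt=-\frac{\Re(e^{2ir}b(\omega))}{16\pi^3r^3}(1-e^{-r}).\qedhere
$$
\end{proof}

\subsection{Proof of parts (i) and (ii)}
By \eqref{d3}, \eqref{b4} and Lemma~\ref{lma.d1}, both $V$ and $\rho$ belong to $\calA$. In particular, $\wh V$ exists as a limit and is H\"older continuous. Since $\wh N-\wh\nu=\wh V/m$, we find
\begin{equation}
a_V(\omega)=a_K\frac{\wh V(2\omega)}{m(2)}+m(2)a_N(\omega)=\frac{m(2)}{16\pi^3}\bigl(\wh V(2\omega)-b(\omega)\bigr).
\label{e3}
\end{equation}
Similarly,
$$
a_\rho(\omega)=a_N(\omega)-a_X\wh V(2\omega)-\chi(2)a_V(\omega)=\frac{\wh V(2\omega)-b(\omega)}{16\pi^3\varepsilon}.
$$
Thus $a_\rho=-f/4\pi^2\varepsilon$ and $a_V=\pi\alpha a_\rho$, which is \eqref{a2}.

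At infinity, $V$ and $\Delta V$ are $O(r^{-3})$. By the interior elliptic estimate, so is $\nabla V$. Gauss's theorem now gives
$$
\int_{\abs{x}<L}\rho\,dx-Z=-\frac1{4\pi\alpha}\int_{\abs{x}=L}\partial_rV\,dS=O(L^{-1}).
$$

\subsection{Proof of part (iii)}
Let $Y$ be the space of real functions in $L^2_{4/5}$, and let $V_s\in Y$ be the solution for the impurity $s\nu$. By \eqref{b1} and Lemma~\ref{lma.b2}, the map $N[\cdot]:Y\to L^2_{9/10}$ is real analytic. By Lemma~\ref{lma.d2}, the convolution with $K$ is compact from $L^2_{9/10}$ to $Y$. So the linearisation of \eqref{d3} at $V_s$ is the identity plus a compact operator.

If $h$ lies in its kernel, then $h\in H^2$ and $-\Delta h=4\pi\alpha\rho'[V_s]h$. By \eqref{c1}, we have $[h,\rho'[V_s]h]\leq0$. Hence $\nabla h=0$ and $h=0$. The implicit function theorem, together with the uniqueness in Theorem~\ref{thm.a1}, shows that $V_s$ is real analytic in $s\in\R$. Also, $V_s=-sK*\nu+O(s^2)$ in $Y$.

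By the trace theorem, $V\mapsto\wh V(2\,\cdot)$ is bounded from $Y$ to $L^2(\Sph)$. Since $Y\subset L^{4/3}\cap L^2$, the series \eqref{b1} shows that the functions
$$
s\mapsto[V_se_\omega,(H_0+V_s-1-it)^{-1}V_se_\omega]
$$
extend to bounded holomorphic functions near any real $s$, uniformly in $t\in(0,1]$ and $\omega$. By Vitali's theorem the same holds for their limits $b_s(\omega)$. Clearly $b_s=O(s^2)$. Thus $f_s$ is analytic and $f_s=s\,m(2)\wh\nu(2\,\cdot)/4\pi+O(s^2)$.
\qed

\section{Proof of Theorem~\ref{thm.a3}}\label{sec.f}

\subsection{The total charge}
By Theorem~\ref{thm.a2}(ii) and \eqref{b4}, we have $Z=\wh N(0)-\wh V(0)/4\pi^2$. The integrals $\int_{1<\abs{x}<L}F_0(z,x)dx$ are bounded uniformly in $z$ and $L$. By Lemmas~\ref{lma.e1} and \ref{lma.e2}, it follows that the integrals $\int_{\abs{x}<L}F(z,x)dx$ have a common majorant in $L^1(\Gamma)$. As $L\to\infty$, they converge to $\Tr(R_0VRVR_0)$ for each $z\neq1$. By dominated convergence and \eqref{b8},
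$$
\wh N(0)=\frac1{2\pi i}\int_\Gamma\partial_z\log d_V(z)\,dz=-\frac1\pi\arg d_V(1+i0).
$$
This proves part (i).

\subsection{Approximation of the scattering matrix}
\begin{lemma}\label{lma.f1}
There exist $V_n\in C_0^\infty$ such that $V_n\to V$ in $L^{4/3}\cap L^2$, $\int V_n\to\wh V(0)$, and the corresponding scattering matrices satisfy $S_n-S\to0$ in the trace norm.
\end{lemma}
\begin{proof}
1. Take a smooth dyadic partition $\sum_{j\geq1}\eta(2^{-j}r)$, equal to $1$ for large $r$, with $\eta\in C_0^\infty(0,\infty)$. Since $V\in\calA$, we can write
$$
V=u_0+\sum_{j\geq1}u_j,\qquad u_0\in L^1\cap L^2,\quad u_j=\eta(2^{-j}r)r^{-3}\Re(a_V(\omega)e^{2ir}).
$$
Choose $V_n\in C_0^\infty$ so that $V_n-\sum_{1\leq j\leq n}u_j\to u_0$ in $L^1\cap L^2$. The first two claims follow.

2. For $v\in L^2$, the operator $\gamma v$ has Hilbert-Schmidt norm $C\norm{v}_2$. Hence the trace norm of $\gamma u\gamma^*$ is at most $C\norm{u}_1$. Consider $\gamma u_j\gamma^*$, $j\geq1$, whose kernel is a constant multiple of $\wh u_j(\omega-\omega')$. Put $L=2^j$. For a multi-index $\kappa$ with $\abs{\kappa}\leq2$, we have $\norm{\partial^\kappa\wh u_j}_2\leq CL^{\abs{\kappa}-3/2}$. For $\abs{p}\leq1$, integration by parts in $r$ shows that $\partial^\kappa\wh u_j(p)=O(L^{-2})$.

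The image of the measure $d\omega\,d\omega'$ under the map $p=\omega-\omega'$ is $2\pi\abs{p}^{-1}dp$ on the ball $\abs{p}<2$. Therefore
$$
\norm{(I-\Delta_{\Sph})^{s/2}\gamma u_j\gamma^*}_\HS\leq CL^{s-3/2}
$$
for $s=0$ and $s=2$, and by interpolation for $s=5/4$. The operator $(I-\Delta_{\Sph})^{-5/8}$ is Hilbert-Schmidt. So the trace norm of $\gamma u_j\gamma^*$ is $O(2^{-j/4})$, and $\gamma V_n\gamma^*\to\gamma V\gamma^*$ in the trace norm.

3. Factorising $u=\abs{u}^{2/3}\cdot\abs{u}^{1/3}\sign u$ and similarly $v$, we see that the trace norm of $\gamma uAv\gamma^*$ is at most $C\norm{u}_{4/3}\norm{v}_{4/3}\norm{A}_{4/3\to4}$. By \eqref{b1}, the boundary values at $1+i0$ of the resolvents of $H_0+V_n$ converge to $R(1+i0)$ in the norm $\norm{\cdot}_{4/3\to4}$. Thus the second term in \eqref{a3} also converges in the trace norm.
\end{proof}

Let $\xi_n$ be the number \eqref{a4} for $V_n$. By Section~\ref{sec.b3} and part (i), $\xi_n\to\xi=-Z$. The operators $S_n-I$ are trace class, and the Birman-Krein formula \cite{BK} gives $\det S_n=e^{-2\pi i\xi_n}$. Passing to the limit, we obtain part (ii).

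\subsection{The index}
We use two known facts. The first is the Birman-Schwinger principle of \cite[Theorem~2.4]{P11}. Suppose that $G(H_0+I)^{-1/2}$ is compact, that $T_0(z)$ is uniformly norm continuous in a rectangle of the upper half-plane resting on a neighbourhood of $1$, and that $J+A_0$ is invertible, where $A_0=\Re T_0(1+i0)$. Then $\Xi$ exists and
\begin{equation}
\Xi=\iindex\bigl(E((-\infty,0);J+A_0),E((-\infty,0);J)\bigr).
\label{f1}
\end{equation}
The first two hypotheses hold for all potentials in $L^{3/2}\cap L^2$, by Section~\ref{sec.b3}.

The second fact concerns potentials of class $C_0^\infty$. If $-1\notin\sigma(S)$, then
\begin{equation}
\xi=\Xi-\frac1{2\pi i}\Tr\log S,
\label{f2}
\end{equation}
with the principal branch of the logarithm. Indeed, let $\mu(\theta)$, $0<\theta<2\pi$, be the spectral flow of the scattering matrix through $e^{i\theta}$ as the energy decreases from $\infty$ to $1$. Then $\xi=-\frac1{2\pi}\int_0^{2\pi}\mu(\theta)d\theta$ by \cite{P01} (see also \cite{GM}), and $\Xi=-\mu(\pi)$ by \cite[Theorem~3.1]{P11}. The difference $\mu(\theta)-\mu(\pi)$ counts, with a sign, the eigenvalues of $S$ between $e^{i\theta}$ and $-1$. Its integral over $\theta$ is the sum of the principal eigenphases, which gives \eqref{f2}.

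Now let $V$ be our solution, and assume that $-1\notin\sigma(S)$. With $\Lambda=\sqrt\pi\,\gamma G^*$ we have
$$
T_0(1+i0)=A_0+i\Lambda^*\Lambda,\qquad S=I-2i\Lambda(J+T_0(1+i0))^{-1}\Lambda^*.
$$
Suppose that $(J+A_0)u=0$. Then $(J+T_0(1+i0))u=i\Lambda^*\Lambda u$, and so $S\Lambda u=-\Lambda u$. Hence $\Lambda u=0$, and then $u=0$. Since $A_0$ is compact, $J+A_0$ is invertible. Thus $\Xi$ exists and is given by \eqref{f1}.

The operators $A_0$ for $V_n$ converge in norm to that for $V$, while $J$ is fixed. So the projections in \eqref{f1} converge in norm. The index is stable under such perturbations \cite[Lemma~4.2]{P11}, and therefore $\Xi_n=\Xi$ for large $n$. By Lemma~\ref{lma.f1}, $-1\notin\sigma(S_n)$ for large $n$, and $\Tr\log S_n\to\Tr\log S=i\sum_j\theta_j$. Passing to the limit in \eqref{f2}, we obtain \eqref{z2}.
\qed

\section{Proof of Theorem~\ref{thm.a4}}\label{sec.g}

\subsection{Notation and preliminaries}
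In this section $\nu_2$ denotes the impurity after the translation by $\ell\omega$. The objects $V_j=U_j+W_j$, $\rho_j$, $N_j$, $G_j$, $J_j$, $R_j$ correspond to $\nu_j$ alone, and $\calG_j$ is the functional $\calG$ for $\nu_j$. The functions $b_2$ and $f_2$ refer to the untranslated impurity. Put $v(x)=V_2(\ell\omega-x)$. This function does not depend on $\ell$ and $\omega$; it is the reflection of the untranslated potential. All estimates below are uniform in $\omega$ and large $\ell$.

Let $V=V_1+V_2$ and $W=W_1+W_2$. We factorise $V$ with $G=(G_1,G_2)$ and $J=J_1\oplus J_2$; the identities \eqref{b2} remain valid. Set
$$
T_{jk}=G_jR_0G_k^*,\quad M_j=(J_j+T_{jj})^{-1},\quad
\mathsf C=\begin{pmatrix}0&M_1T_{12}\\ M_2T_{21}&0\end{pmatrix}.
$$
The operators $M_j$ are bounded on $\Gamma$, and
\begin{equation}
(J+T_0)^{-1}=(I+\mathsf C)^{-1}(M_1\oplus M_2).
\label{g1}
\end{equation}
Let $\kappa(z)=\norm{T_{12}}_\HS=\norm{T_{21}}_\HS$, so that $\kappa(z)^2=(\abs{V_1}*\abs{v}*\abs{g_z}^2)(\ell\omega)$. By Theorem~\ref{thm.a2}, $\abs{V_1}*\abs{v}\leq C\jap{x}^{-3}\log(2+\abs{x})$. Using \eqref{b5}, we get
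\begin{equation}
\sup_\Gamma\kappa\leq C\ell^{-1}\log\ell,\qquad \int_\Gamma\kappa^2\abs{dz}\leq C\ell^{-3}\log^2\ell .
\label{g2}
\end{equation}
In particular, \eqref{g1} and \eqref{b2} show that $\beta(V)$ is bounded uniformly in $\ell$.

\subsection{The superposition is almost optimal}
\begin{lemma}\label{lma.g1}
If $\calG$ corresponds to $\nu_1+\nu_2$, then $e(\nu_1+\nu_2)=\calG(W)+O(\ell^{-7/2})$.
\end{lemma}
\begin{proof}
1. The derivative $\calG'(W)$ is the function
$$
u=\rho[V]-\rho_1-\rho_2=N[V]-N_1-N_2 .
$$
By \eqref{g1}, the operator $(J+T_0)^{-1}-M_1\oplus M_2$ has off-diagonal blocks of norm $O(\kappa)$ and diagonal blocks of norm $O(\kappa^2)$. By \eqref{b5}, $\int_\Gamma\norm{G_jg_z^x}^2\abs{dz}\leq C\phi_j(x)^2$, where $\phi_j^2=\abs{V_j}*w$. So \eqref{b2} and \eqref{g2} give
$$
\abs{u}\leq C\ell^{-1}\log\ell\;\phi_1\phi_2+C\ell^{-2}\log^2\ell\;(\phi_1^2+\phi_2^2).
$$
The function $\phi_1^2$ lies in $L^q_{\rm loc}$ for all $q<\infty$ and is $O(r^{-3}\log r)$ at infinity. The same holds for $\phi_2^2$ after translation. Hence, for a fixed $p\in(1,2]$, we have $\norm{\phi_j^2}_p\leq C$ and $\norm{\phi_1\phi_2}_p\leq C\ell^{3/p-3}\log^2\ell$. It follows that
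$$
\norm{u}_{10/7}+\norm{u}_2=O(\ell^{-7/4}).
$$

2. Put $h=K*u$. Since $K\in L^{30/29}$, Young's inequality and Lemma~\ref{lma.d2} give
$\norm{h}_{3/2}+\norm{h}_{H^1}=O(\ell^{-7/4})$.
By \eqref{b7}, the map $\rho[\cdot]$ is Lipschitz in a fixed $L^2$ neighbourhood of $V$, uniformly in $\ell$. Therefore
$$
\calG(W+h)-\calG(W)=[u,h]+O(\norm{h}_{H^1}^2)=O(\ell^{-7/2}).
$$
By the definition of $K$, we have $-\Delta h/4\pi\alpha+X*h=u$. Consequently
$$
\calG'(W+h)=N[V+h]-N[V].
$$
By \eqref{b7} and Lemma~\ref{lma.b2}(ii), the $L^{6/5}$ norm of this function is $O(\ell^{-7/4})$. Apply \eqref{c2} with $W+h$ in place of $W$, first to all $Q$ and then to $Q=Q_{V+h}$. Since $D(\cdot)\leq C\norm{\cdot}_{6/5}^2$, we get
$$
0\leq e(\nu_1+\nu_2)-\calG(W+h)\leq\frac\alpha2D\bigl(\calG'(W+h)\bigr)=O(\ell^{-7/2}).\qedhere
$$
\end{proof}

\subsection{The energy of the superposition}
\begin{lemma}\label{lma.g2}
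One has
\begin{multline*}
\calE(V)-\calE(V_1)-\calE(V_2)
\\
=[V_1,\rho_2]+[V_2,N_1]+\frac{\Re\bigl(e^{2i\ell}b_1(\omega)b_2(-\omega)\bigr)}{16\pi^3\ell^3}+O(\ell^{-3-\delta}).
\end{multline*}
\end{lemma}
\begin{proof}
1. By \eqref{c1}, $\calE(V)=\int_0^1[V,\rho[sV]]\,ds$. We substitute the contour integral for $\rho[sV]$. Fubini's theorem applies, since the integrand is bounded by $C\abs{V}(\abs{V}*\abs{x}^{-2})\in L^1$. By \eqref{b8},
$$
\calE(V)=-\frac1{2\pi i}\int_\Gamma\log d_V(z)\,dz,
$$
and similarly for $V_1$, $V_2$. We have $I+JT_0=(I+\mathsf A)(I+\mathsf C)$ with $\mathsf A=J_1T_{11}\oplus J_2T_{22}$. Since $\Tr\mathsf A\mathsf C=0$, it follows that $d_V=d_{V_1}d_{V_2}\det_2(I+\mathsf C)$. Next,
$$
\log{\det}_2(I+\mathsf C)=-\Tr(M_1T_{12}M_2T_{21})+O(\kappa^3),
$$
and $G_j^*M_jG_j=V_j-V_jR_jV_j$. By \eqref{g2}, up to $O(\ell^{-7/2})$ the left hand side in the lemma equals
\begin{multline*}
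\frac1{2\pi i}\int_\Gamma\Tr\bigl((V_1-V_1R_1V_1)R_0(V_2-V_2R_2V_2)R_0\bigr)dz
\\
=-[V_1,X*V_2]+[V_1,N_2]+[V_2,N_1]+\Theta,
\end{multline*}
where
$$
\Theta=\frac1{2\pi i}\int_\Gamma\Tr(V_1R_1V_1R_0V_2R_2V_2R_0)\,dz .
$$
The first two terms add up to $[V_1,\rho_2]$.

2. It remains to compute $\Theta$. Replace the four explicit factors $V_j$ by functions $u_1,\dots,u_4$, each bounded in modulus by the factor it replaces. Split every $u_i$ into the powers $1/3$ and $2/3$. Attach the former to $R_1$ and $R_2$, which gives bounded operators, and the latter to the two copies of $R_0$, which gives Hilbert-Schmidt operators. By \eqref{b5}, the integral of the modulus of the trace is at most
$$
C\bigl(\abs{V_1}^{4/3}*\abs{v}^{4/3}*w\bigr)(\ell\omega)\prod_i\norm{u_i}_{4/3}^{1/3}
\leq C\ell^{-3}\prod_i\norm{u_i}_{4/3}^{1/3}.
$$
So we may restrict these factors to the balls of radius $\ell^{1/4}$ centred at $0$ and $\ell\omega$, with an error $O(\ell^{-3-\delta})$.

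As in Lemma~\ref{lma.e2}, only the points $z=1\pm it$ with $t<\ell^{-3/4}$ now contribute. By \eqref{e2}, for $z=1+it$ the kernel of $R_0$ between the points $y$ and $\ell\omega+y'$ of the two balls is
$$
(4\pi\ell)^{-1}e^{i\ell-t\ell/2}\bigl(e_\omega(y)e_{-\omega}(y')+O(\ell^{-1/2})\bigr).
$$
The main term has rank one. The error is estimated in the Hilbert-Schmidt norm as above. Using \eqref{e1}, we see that the trace equals
$$
(4\pi\ell)^{-2}e^{2i\ell-t\ell}\bigl(b_1(\omega)b_2(-\omega)+O(\ell^{-\delta})\bigr).
$$
Applying $\frac1\pi\Re\int dt$, we obtain the required formula for $\Theta$.
\end{proof}

\subsection{Completion of the proof}
We have $e(\nu_j)=\calG_j(W_j)$ and $-\Delta W_2=4\pi\alpha(\rho_2-\wt\nu_2)$. Hence
$$
\calG(W)-e(\nu_1)-e(\nu_2)=\calE(V)-\calE(V_1)-\calE(V_2)-[W_1,\rho_2]-[W_2,\wt\nu_1].
$$
For large $\ell$, near the supports of $U_1$, $\nu_1$ and $\wt\nu_1$ we have $W_2=V_2$ and $-\Delta V_2=4\pi\alpha\rho_2$. Therefore
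$$
[V_1-W_1,\rho_2]-[W_2,\wt\nu_1]=[U_1,\rho_2]-[V_2,\wt\nu_1]=-\int V_2\,d\nu_1 .
$$
By Lemmas~\ref{lma.g1} and \ref{lma.g2}, the interaction energy is
$$
\bigl(v*(N_1-\nu_1)\bigr)(\ell\omega)+\frac{\Re\bigl(e^{2i\ell}b_1(\omega)b_2(-\omega)\bigr)}{16\pi^3\ell^3}+O(\ell^{-3-\delta}).
$$
Write $p_1=\wh V_1(2\omega)$, $p_2=\wh v(2\omega)$, $q_1=b_1(\omega)$, $q_2=b_2(-\omega)$. Then $f_1(\omega)=(q_1-p_1)/4\pi$ and $f_2(-\omega)=(q_2-p_2)/4\pi$. By Lemma~\ref{lma.d1}, Lemma~\ref{lma.e2} and \eqref{e3}, the amplitude of the convolution $v*(N_1-\nu_1)$ at $\omega$ is
$$
\frac{m(2)(p_2-q_2)}{16\pi^3}\cdot\frac{p_1}{m(2)}-\frac{q_1p_2}{16\pi^3}.
$$
Adding $q_1q_2/16\pi^3$, we get
$$
\frac{(p_1-q_1)(p_2-q_2)}{16\pi^3}=\frac{f_1(\omega)f_2(-\omega)}{\pi},
$$
which proves Theorem~\ref{thm.a4}.
\qed

\end{document}
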